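\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The planar cubic NLS system with infinite mass]{Global well-posedness and scattering for the planar defocusing cubic Schr\"odinger system with infinite mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation on $\R^2$ for infinitely many particles, $i\partial_t\gamma=[-\Delta+\rho_\gamma,\gamma]$. Every nonnegative datum in the Schatten class $\fS^{4/3}$ is shown to generate a global solution which scatters and has density in $L^2_{t,x}$. The data may have infinite mass and infinite energy, and no smallness or symmetry is assumed. For solutions with square integrable density the exponent $4/3$ is optimal. The proof uses $l^2$-valued long time Strichartz estimates and an interaction Morawetz estimate localized both in frequency and in the spectrum of $\gamma$.
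\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the Cauchy problem for the infinite cubic system
\begin{equation}\label{sys}
\begin{cases}
i\partial_tu_j+\Delta u_j=\big(\sum_{k\ge1}|u_k|^2\big)u_j,\\
u_j(0)=u_{0,j},
\end{cases}
\qquad j\ge1,
\end{equation}
where $u_j:\R\times\R^2\to\mathbb C$. With one nonzero component it is the mass-critical defocusing Schr\"odinger equation. We identify $u=(u_j)$ with the operator $c\mapsto\sum_jc_ju_j$ from $l^2$ to $L^2(\R^2)$. Then $\gamma=uu^*$ has density $\rho_\gamma=|u|^2:=\sum_j|u_j|^2$ and solves
\begin{equation}\label{vn}
i\partial_t\gamma=[-\Delta+\rho_\gamma,\gamma].
\end{equation}
This is the mean field equation of a quantum gas with repulsive contact interaction, and every compact $\gamma_0\ge0$ can be written as $u_0u_0^*$. The mass is $\Tr\gamma$. All Schatten norms of $\gamma$ are conserved and scale invariant, and $\gamma\in\fS^\alpha$ if and only if $u\in\fS^{2\alpha}$.

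For a single equation, Dodson \cite{D} proved scattering for all data in $L^2(\R^2)$. Yang and Zhao \cite{YZ} extended his theorem to an infinite resonant system, with data satisfying $\sum_j(1+j^2)\|u_{0,j}\|_{L^2}^2<\infty$. Their idea was to prove the long time Strichartz and Morawetz estimates only for the pointwise $l^2$ norm $|u|$, and to recover finer information in $j$ from a linear estimate. Focusing systems were treated in \cite{CGHY}. Wang \cite{W} has recently given a direct proof of Dodson's theorem which covers all finite Hamiltonian systems with nonnegative quartic potential. In all these works the mass is finite.

The dispersive theory at infinite mass starts from the inequality of Frank, Lewin, Lieb and Seiringer \cite{FLLS},
\begin{equation}\label{flls}
\|\rho_{e^{it\Delta}\gamma_0e^{-it\Delta}}\|_{L^2(\R\times\R^2)}\lesssim\|\gamma_0\|_{\fS^{4/3}},
\end{equation}
in which $4/3$ cannot be increased. It yields scattering for \eqref{vn} for small data in $\fS^{4/3}$. Frank and Sabin \cite{FS} obtained large global solutions in Schatten classes when $\rho_\gamma$ is replaced by $w*\rho_\gamma$ with a subcritical interaction $w$. Lewin and Sabin \cite{LS} proved asymptotic stability of planar homogeneous gases under small perturbations. Global solutions of finite relative energy near the Fermi sea were constructed by Chen, Hong and Pavlovi\'c \cite{CHP}. See also \cite{HH,HR}. To our knowledge the large data problem for \eqref{vn} in $\fS^\alpha$ has been open for every $\alpha>1$. We solve it in the whole range allowed by \eqref{flls}, including the endpoint.

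\begin{theorem}\label{main}
Let $\gamma_0=u_0u_0^*\in\fS^{4/3}$. Then \eqref{sys} has a unique global solution $u\in C(\R;\fS^{8/3})$ with $|u|\in L^4_{t,\mathrm{loc}}L^4_x$. It satisfies
\[
\|\rho_\gamma\|_{L^2(\R\times\R^2)}\le C(\|\gamma_0\|_{\fS^{4/3}}),
\]
and there are $u^\pm\in u_0+\fS^2$ with $\|u(t)-e^{it\Delta}u^\pm\|_{\fS^2}\to0$ as $t\to\pm\infty$. In particular $e^{-it\Delta}\gamma(t)e^{it\Delta}$ converges in $\fS^{4/3}$.

For every $\alpha>4/3$ there is a nonnegative $\gamma_0\in\fS^\alpha$ for which no solution with $\rho_\gamma\in L^2([0,T]\times\R^2)$ exists, for any $T>0$.
\end{theorem}

If the first part fails, there is an almost periodic solution $u$ on $[0,\infty)$ with frequency scale $N(t)\le1$ and frequency center $\xi(t)$. Put $V=|u|^2$. We exclude this solution by two estimates, in which $\ep$ is a small constant. The notation is explained in Sections 4 and 5.

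\begin{theorem}[Long time Strichartz estimate]\label{LTS}
If $\int_IN^3\,dt\le\ep a$, every $l^2$-valued solution of $i\partial_tz+\Delta z=Vz$ satisfies $\|P_{>a}z\|_{\cV(I)}\lesssim\|z\|_{L^2_xl^2}$.
\end{theorem}

\begin{theorem}[Frequency localized interaction Morawetz estimate]\label{FLM}
There is a bounded function $\delta(L)$, tending to $0$ as $L\to\infty$, such that for every compact interval $I$ with $\int_IN^3\,dt=\ep L$,
\[
\|V\|_Z^2:=\int_I\int_{\R^2}\min(|\xi|,L)\,|\hat V(t,\xi)|^2\,d\xi\,dt\le\delta(L)L .
\]
\end{theorem}

The outline is that of \cite{D}. From \cite{YZ} we take the use of $l^2$-valued estimates that do not depend on the number of components. Infinite mass causes two new difficulties. First, the bilinear estimates of \cite{D,YZ} carry the total mass as a factor. We split $\gamma$ into dyadic spectral blocks, and on each block we combine a trace class estimate with a Hilbert--Schmidt estimate. Second, the Morawetz functional and the energy are infinite. We use them only for the first $n$ eigenfunctions, and treat the others as an external potential. The resulting error is the mass $M_n$ of the first $n$ eigenfunctions times a quantity $\theta_n$ which is, up to logarithms, the Hilbert--Schmidt norm of the rest. At the exponent $4/3$ we still have $\liminf M_n\theta_n=0$.

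\begin{remark}
For $4/3<\alpha<3/2$, the estimates of \cite{FS} give local solutions whose density lies in other mixed Lebesgue spaces. We make no claim about their large data behavior, nor about the focusing equation.
\end{remark}

Section 2 contains the local theory, and Section 3 constructs the almost periodic solution. Section 4 collects function spaces and two bilinear estimates. Theorem \ref{LTS} is proved in Section 5, using estimates whose proofs are given in Section 6. Section 7 proves Theorems \ref{FLM} and \ref{main}.

\medskip
\noindent\textbf{Notation and preliminaries.}
We write $\|\cdot\|_r$ for the $\fS^r$ norm and $\|\cdot\|_\infty$ for the operator norm, so that $\|u\|_2=\|u\|_{L^2_xl^2}$. We put $\langle u,v\rangle=\sum_ju_j\bar v_j$ pointwise in $(t,x)$. A Lebesgue norm of $u$ means that of $|u|$, and $L^q$ without subscripts refers to space-time. Solutions are understood in Duhamel form, and $\cD F=\int_{t_0}^te^{i(t-s)\Delta}F(s)\,ds$. Let $D=-i\nabla$. Fix a smooth radial $\chi$ with $0\le\chi\le1$, equal to $1$ on $|\xi|\le1$ and to $0$ on $|\xi|\ge2$. Set
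\[
S_{\le a}=\chi(D/a),\quad S_a=S_{\le a}-S_{\le a/2},\quad S_{>a}=1-S_{\le a},\quad \psi_a(x)=a^2(1+a|x|)^{-10}.
\]
Sums over frequencies $b\le a$ run over $b=a,a/2,a/4,\dots$.

\section{Local well-posedness and small data scattering}
Let $X=L^{10/3}_tL^5_x$ and $Y=L^{10/9}_tL^{5/3}_x$.

\begin{proposition}[Strichartz estimates]
We have
\begin{gather}
\|e^{it\Delta}u_0\|_{L^4}\lesssim\|u_0\|_{8/3},\qquad\|e^{it\Delta}u_0\|_X\lesssim\|u_0\|_{20/7},\label{str}\\
\sup_t\|\cD F\|_2+\|\cD F\|_{L^4}+\|\cD F\|_X\lesssim\min(\|F\|_Y,\|F\|_{L^{4/3}}).\label{duh}
\end{gather}
\end{proposition}
\begin{proof}
By \cite[Theorem 1]{FLLS} and \cite[Theorem 8]{FS}, if $1\le q<3$, $1/p+1/q=1$ and $(h_j)$ is orthonormal, then
\[
\Big\|\sum_j\nu_j|e^{it\Delta}h_j|^2\Big\|_{L^p_tL^q_x}\lesssim\|\nu\|_{l^{2q/(q+1)}}.
\]
Take $q=2$ and $q=5/2$ and use the singular value decomposition to get \eqref{str}. The scalar Strichartz estimates and Minkowski's inequality give \eqref{duh}.
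\end{proof}

Thus the Duhamel term has finite mass even when $u$ does not. Moreover
\[
\||u|^2u-|v|^2v\|_Y\lesssim(\|u\|_X^2+\|v\|_X^2)\|u-v\|_X,\qquad\|Vz\|_Y\le\|V\|_{L^{5/3}_tL^{5/2}_x}\|z\|_X,
\]
and the first bound also holds with $L^{4/3},L^4$ in place of $Y,X$. Contraction and subdivision of the time interval therefore give the following, as in the scalar case.

\begin{theorem}\label{local}
\begin{enumerate}
\item Each $u_0\in\fS^{8/3}$ generates a maximal solution, locally in $X\cap L^4$ and unique in $L^4_{t,\mathrm{loc}}L^4_x$. If $\|e^{it\Delta}u_0\|_{X(I)}\le\delta_0$, it exists on $I$ and $\|u\|_{X(I)}\le2\delta_0$. If its $X$ norm is finite forward in time, then it is forward global, its forward $L^4$ norm is bounded in terms of this norm and $\|u_0\|_{8/3}$, and $e^{-it\Delta}u(t)-u_0$ converges in $\fS^2$. Data may also be prescribed at $t=\pm\infty$.
\item (Stability) Suppose $i\tilde u_t+\Delta\tilde u=|\tilde u|^2\tilde u+e$ and $\|\tilde u\|_{X(I)}\le A$. If $\delta=\|e\|_{Y(I)}+\|(u-\tilde u)(t_0)\|_{20/7}$ is small in terms of $A$, then $u$ exists on $I$ and $\|u-\tilde u\|_{X(I)}\lesssim_A\delta$. On compact time intervals the solution map is continuous from $\fS^{8/3}$ to $C_t\fS^{8/3}\cap L^4$.
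\item If $V$ is real and $\|V\|_{L^{5/3}_tL^{5/2}_x(I)}\le A$, then $iz_t+\Delta z=Vz$ has a unitary propagator (cf.\ \cite{Y}), and $\|z\|_{X(I)}\lesssim_A\|z\|_{20/7}$, $\|z\|_{L^4(I)}\lesssim_A\|z\|_{8/3}$. In particular $u^*u$ is conserved by \eqref{sys}.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of the last assertion of Theorem \ref{main}]
Let $\alpha>4/3$. By \cite[Proposition 1]{FLLS}, \eqref{flls} fails for nonnegative operators in $\fS^\alpha$. After time translation and scaling we obtain $\gamma_k\ge0$ with $\|\gamma_k\|_\alpha\le2^{-k}$ whose free density has norm at least $k$ in $L^2([0,1/k]\times\R^2)$. Let $u_0u_0^*=\sum_k\gamma_k$. Then $e^{it\Delta}u_0\notin L^4([0,T]\times\R^2)$ for all $T>0$. By \eqref{duh}, no solution can belong to that space.
\end{proof}

\section{Reduction to an almost periodic critical element}
We use the method of \cite{KM,TVZ}. Let $A(m)$ be the supremum of $\|u\|_X$ over all solutions with $\|u\|_{8/3}^{8/3}\le m$, and let $m_0=\sup\{m:A(m)<\infty\}>0$. By Theorem \ref{local} it remains to prove $m_0=\infty$. Assume from now on that $m_0<\infty$.

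By the singular value decomposition we may restrict to solutions for which $u^*u=\operatorname{diag}(\lambda_j)$ with $\lambda_1\ge\lambda_2\ge\cdots$. Call these \emph{ordered}. Let $1_{\le k}$ and $1_{>k}$ be the coordinate projections in $l^2$. On bounded subsets of $\fS^{8/3}$, ordered solutions satisfy
\begin{equation}\label{tail}
\lambda_j\lesssim j^{-3/4},\qquad\|u1_{>k}\|_{20/7}^{20/7}\lesssim k^{-1/14}.
\end{equation}
The symmetries we use are spatial translations, dilations and Galilean transformations. A \emph{critical element} is an ordered maximal solution with $\|u\|_{8/3}^{8/3}\le m_0$ and infinite $X$ norm in both time directions.

\begin{theorem}\label{crit}
There are a critical element $u$ whose lifespan contains $[0,\infty)$, a partition of $[0,\infty)$ into intervals $J_k$ with $\|u\|_{X(J_k)}=1$, and locally Lipschitz functions $0<N(t)\le1$ and $\xi(t)$ with the following properties. Here $V=|u|^2$, and $N_k$ is the value of $N$ at the left endpoint of $J_k$.
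\begin{enumerate}
\item[(a)] $|J_k|\sim N_k^{-2}$, $N\sim N_k$ on $J_k$, and $|N'|+|\xi'|\lesssim N^3$.
\item[(b)] $\varpi(R):=\sup_t\|\mathbf 1_{|D-\xi(t)|\ge RN(t)}u(t)\|_{8/3}\to0$ as $R\to\infty$.
\item[(c)] $\int_{J_k}\int\min(|\xi|,N_k)|\hat V|^2\,d\xi\,dt\gtrsim N_k$.
\item[(d)] $\|V\|_{L^2(I\times\R^2)}\to0$ uniformly as $\int_IN^2\,dt\to0$.
\end{enumerate}
\end{theorem}

This follows from a compactness statement.

\begin{proposition}\label{PS}
Let $u_n$ be ordered solutions with $\limsup\|u_n\|_{8/3}^{8/3}\le m_0$, whose $X$ norms on $t\ge0$ and on $t\le0$ both tend to infinity. Modulo symmetries, a subsequence of $u_n(0)$ converges in $\fS^{20/7}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{crit}]
The definition of $m_0$ provides a sequence as in Proposition \ref{PS}. By stability its limit generates a critical element. Applying the proposition again, the orbit of any critical element is precompact modulo symmetries in $\fS^{20/7}$. It is also precompact in $\fS^{8/3}$, because $u^*u$ is fixed.

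Partition the lifespan into intervals $J_k=[t_k,t_{k+1}]$, $k\in\mathbb Z$, of unit $X$ norm. Write $u(t_k,x)=N_ke^{ix\cdot\xi_k}\phi_k(N_k(x-x_k))$, with $\phi_k$ in a compact set $\mathcal C$. By stability, we may take $\mathcal C$ to consist of data of critical elements. The time needed to accumulate unit $X$ norm is positive and continuous on $\mathcal C$, so $|J_k|\sim N_k^{-2}$. After undoing the symmetry, the restrictions $u|_{J_k}$ lie in a compact subset of $C_t\fS^{8/3}\cap L^4$ consisting of nonzero solutions. Symmetries whose parameters leave every compact set tend weakly to zero. Hence $N_{k+1}\sim N_k$ and $|\xi_{k+1}-\xi_k|\lesssim N_k$. Define $N(t)$ and $\xi(t)$ by linear interpolation. Then (a) holds, and (b)--(d) follow from compactness.

To arrange $N\le1$, let $k_l$ maximize $N_k$ over $|k|\le l$. On one side of $t_{k_l}$ there are $l$ consecutive intervals of length $\gtrsim N_{k_l}^{-2}$. A limit point of $\phi_{k_l}$ therefore generates a critical element all of whose intervals on one side of $t=0$ have length $\gtrsim1$. Apply the above to this element, reverse time if necessary, and rescale.
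\end{proof}

\begin{proof}[Proof of Proposition \ref{PS}]
We pass to subsequences freely. The matrices $u_n^*u_n$ converge entrywise to a diagonal matrix $\Lambda$ with $\Tr\Lambda^{4/3}\le m_0$. For large $n$ we have $\|e^{it\Delta}u_n(0)\|_X\ge\delta_0$. By \eqref{str} and \eqref{tail}, the $X$ norm of some fixed component is bounded below. So is its $L^4$ norm, by interpolation with $L^3_tL^6_x$. The inverse Strichartz theorem \cite{MV} states that such a bounded sequence in $L^2$ has a nonzero weak limit after applying symmetries and the free flow. After applying these symmetries and translating time, we have
\[
u_n(t_n)=e^{it_n\Delta}(\phi+r_n),\qquad\phi\ne0,\qquad r_n\rightharpoonup0\ \text{componentwise}.
\]
Here $t_n\equiv0$ or $t_n\to\pm\infty$, and the $X$ norms diverge on both sides of $t_n$. The second bound in \eqref{tail} holds for $\phi$ and $r_n$. Also $r_n^*r_n\to B:=\Lambda-\phi^*\phi\ge0$ entrywise.

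Suppose $B\ne0$. McCarthy's inequality \cite{Mc} gives $\Tr(\phi^*\phi)^{4/3}+\Tr B^{4/3}\le\Tr\Lambda^{4/3}$, so both terms are less than $m_0$. If $k_n\to\infty$ slowly enough, then $r_n'=r_n1_{\le k_n}$ satisfies $\limsup\|r_n'\|_{8/3}^{8/3}\le\Tr B^{4/3}$ and $\|r_n-r_n'\|_{20/7}\to0$. Let $v$ be the solution with $\|v(t_n)-e^{it_n\Delta}\phi\|_2\to0$, and let $w_n$ be the solution with $w_n(t_n)=e^{it_n\Delta}r_n'$. They are global and uniformly bounded in $X$.

We claim that $|w_n|\to0$ in $L^3_{\mathrm{loc}}$. By local smoothing and the Christ--Kiselev lemma \cite{CK}, each component is bounded in $L^2_tH^{1/2}_{\mathrm{loc}}$. Its time derivative is bounded in $L^{10/9}_{\mathrm{loc}}H^{-2}$, so it is precompact in $L^2_{\mathrm{loc}}$. By Theorem \ref{local}(3), $w_n1_{>k}$ is uniformly small in $X$ for large $k$. Hence $w_n\to w$ in $L^3_{\mathrm{loc}}l^2$ for some $w\in X$. Testing Duhamel's formula against free waves gives
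\[
w(t)=-i\int_{\lim t_n}^te^{i(t-s)\Delta}|w|^2w\,ds .
\]
By \eqref{duh} and subdivision, $w=0$, as claimed.

Approximating $|v|$ in $X$ by bounded functions of compact support, we get $|v||w_n|\to0$ in $L^{5/3}_tL^{5/2}_x$. So $v+w_n$ solves \eqref{sys} up to an error which tends to $0$ in $Y$. By stability $u_n$ is bounded in $X$, a contradiction.

Thus $B=0$ and $r_n\to0$ in $\fS^{20/7}$. If $t_n\to\pm\infty$, small data theory bounds the $X$ norm of $u_n$ on one side of $t_n$. Hence $t_n\equiv0$.
\end{proof}

\section{$V^p_\Delta(l^2)$ spaces and two bilinear estimates}
For continuous $\zeta:I\to\fS^r$ put $\tilde\zeta=e^{-it\Delta}\zeta$ and
\[
\|\zeta\|_{V^s_\Delta(I;\fS^r)}=\sup_t\|\zeta(t)\|_r+\sup_{t_0<t_1<\cdots}\Big(\sum_i\|\tilde\zeta(t_{i+1})-\tilde\zeta(t_i)\|_r^s\Big)^{1/s}.
\]
Our main space is $\cV(I)=V^{20/11}_\Delta(I;\fS^2)$. A \emph{control} is a function $\omega=\omega(s,t)\ge0$ that is additive over adjacent intervals and has total mass at most $1$. Clearly
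\begin{equation}\label{control}
\Big\|\int_s^te^{-i\tau\Delta}F\,d\tau\Big\|_2\le A\,\omega(s,t)^\theta,\quad\theta\ge\tfrac{11}{20}\quad\Longrightarrow\quad\|\cD F\|_{\cV}\lesssim A .
\end{equation}
A product of powers of controls is bounded by a multiple of a power of their average, the exponents being added. We therefore denote all controls by $\omega$.

The next lemma is the transfer principle of \cite{HHK}.

\begin{lemma}\label{transfer}
Let $\|\zeta\|_{V^s_\Delta(I;\fS^r)}\le A$ and $\sup_t\|\zeta\|_r\le\beta\le A$, and let $q>s$. Let $T(t)$ be linear maps into a normed space $\mathcal B$. Suppose $\|T(t)e^{it\Delta}g\|_{L^q(I;\mathcal B)}\le\|g\|_r$ for all $g$ in a subspace containing the values of $\tilde\zeta$. Then $\|T\zeta\|_{L^q(I;\mathcal B)}\lesssim A^{s/q}\beta^{1-s/q}$.
\end{lemma}
\begin{proof}
For $l\ge0$, stop each time $\tilde\zeta$ has moved by $2^{-l}\beta$. This gives a step function with $O((2^lA/\beta)^s)$ steps, within $2^{-l}\beta$ of $\tilde\zeta$. The difference of two successive step functions contributes $O(2^{-l}\beta(2^lA/\beta)^{s/q})$. Sum over $l$.
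\end{proof}

In particular $\cV\subset L^4$, and $L^2_t$ estimates for free waves extend to $\cV$. The following lemma passes from finite mass to infinite mass.

\begin{lemma}\label{upgrade}
Let $T(t):l^2\to L^2$ satisfy $\|T(\cdot)h\|_{\cV(I)}\le H\|h\|_{l^2}$ for all $h$. If $c\in\fS^{8/3}$ and $\sup_t\|T(t)c\|_{8/3}\le\beta$, then $\|Tc\|_{L^4}\lesssim(H\|c\|_{8/3})^{2/3}\beta^{1/3}$.
\end{lemma}
\begin{proof}
Given a partition, let $T_i$ be the increments of $e^{-it\Delta}T(t)$. The column operator $T'=(T_i)_i$ from $l^2$ to $\bigoplus_iL^2$ has norm at most $H$. For mutually orthogonal projections $Q_i$ and $r\ge2$ one has $\sum_i\|Q_iK\|_r^r\le\|K\|_r^r$, by interpolation between $r=2$ and $r=\infty$. Take $K=T'c$. Then $Tc$ has norm $O(H\|c\|_{8/3})$ in $V^{8/3}_\Delta(\fS^{8/3})$. Apply Lemma \ref{transfer} and \eqref{str}.
\end{proof}

The first bilinear estimate is of Hilbert--Schmidt type. Compare \cite{CHP}.

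\begin{lemma}\label{HS}
If $\Gamma$ is a finite rank operator on $L^2(\R^2)$ whose range has Fourier support in a ball of radius $b$, then
$\|\rho_{e^{it\Delta}\Gamma e^{-it\Delta}}\|_{L^2_t\dot H^{1/2}_x}\lesssim b^{1/2}\|\Gamma\|_2$.
\end{lemma}
\begin{proof}
The space-time Fourier transform of the density at $(\tau,k)$ is a multiple of
\[
\int\hat\Gamma(\xi,\xi-k)\,\delta(\tau+2k\cdot\xi-|k|^2)\,d\xi .
\]
The measure here gives the ball mass $O(b/|k|)$. Apply Cauchy--Schwarz and integrate in $\tau$ and $k$.
\end{proof}

The second is a first order variant of the bilinear virial argument of \cite{PV}.

\begin{lemma}\label{virial}
Let $w$ take values in $\fS^2$ and solve $iw_t+\Delta w=Ww+\cN$ on $I$, with $W$ real. Suppose that $\hat w$ is supported in $|\xi-\xi_0|\le3a$ and $\hat g$ in $|\xi-\xi_0|\ge16a$. Then for $0<b\le a$,
\[
\int_I\int(\psi_b*|w|^2)\,|e^{it\Delta}g|^2\lesssim\frac ba\,\|g\|_2^2\Big(\sup_t\|w\|_2^2+\big\||w||\cN|\big\|_{L^1}\Big).
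\]
\end{lemma}
\begin{proof}
By splitting $g$ into four sectors and approximating, we may assume that $\hat g$ has compact support in $(\xi-\xi_0)\cdot e\ge11a$, for a unit vector $e$. Choose a real Schwartz function $h$ on $\R$ with $\hat h$ supported in $[-a,a]$, $|h|\ge1$ on $[-1/a,1/a]$, and $\|h\|_{L^2}^2\sim1/a$. Let $\Phi(s)=\int_{-\infty}^sh^2$. Put $v=e^{it\Delta}g$ and $\Psi=v(x)\otimes w(y)$. Evaluate $h$ and $\Phi$ at $e\cdot(x-y)-s_0$. Since $h$ is real, the local mass identities give
\[
\frac d{dt}\iint\Phi|\Psi|^2=2\iint\im\big\langle e\cdot(\nabla_x-\nabla_y)(h\Psi),h\Psi\big\rangle+2\iint\Phi\,|v(x)|^2\im\langle\cN,w\rangle(y).
\]
On the Fourier support of $h\Psi$, the symbol of $e\cdot(D_x-D_y)$ is at least $11a-3a-2a=6a$. So the first term on the right is at least $12a\iint h^2|\Psi|^2$. As $0\le\Phi\lesssim1/a$, we obtain
\[
\int_I\iint_{|e\cdot(x-y)-s_0|\le1/a}|\Psi|^2\lesssim a^{-2}\|g\|_2^2\Big(\sup_t\|w\|_2^2+\big\||w||\cN|\big\|_{L^1}\Big).
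\]
Now use $\psi_b(x)\le b^2(1+b|e\cdot x|)^{-10}$ and sum over $s_0\in a^{-1}\mathbb Z$.
\end{proof}

\section{Long time Strichartz estimate}
From now on $u$ is the solution of Theorem \ref{crit}, and constants may depend on it. Discard its zero components and write $u_j=\lambda_j^{1/2}f_j$, with $f=(f_j)$ orthonormal. A \emph{wave} is an $\fS^2$-valued solution of $iz_t+\Delta z=Vz$, indexed by any separable Hilbert space. Its singular values are constant in time. For $m=1,2,4,\dots$, the block $u^m=(u_j)_{m\le j<2m}$ is a wave of rank at most $m$, and
\[
\|u^m\|_\infty^2\le\lambda_m\lesssim m^{-3/4},\qquad\|u^m\|_2^2\le m\lambda_m .
\]

Define $P_{\le a}=\chi((D-\xi(t))/a)$, $P_a=P_{\le a}-P_{\le a/2}$ and $P_{>a}=1-P_{\le a}$. If $k_a$ is the kernel of $S_{\le a}$, then
\[
P_{\le a}z=\int k_a(y)\tau_yz\,dy,\qquad\tau_yz=e^{i\xi(t)\cdot y}z(\cdot-y).
\]
Note that $|P_{\le a}z|^2$ has Fourier support in $|\xi|\le4a$.

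Let $\sigma(I)=\int_IN^3\,dt$. A compact interval $I\subset[0,\infty)$ is an \emph{$a$-interval} if $\sigma(I)\le\ep a$. It is then a union of $\lceil a/b\rceil$ $b$-intervals. On $I$ the functions $N$ and $\xi$ vary by at most $C\ep a$, and we take $\ep$ so small that $C\ep\le\min(2^{-30},\sqrt\ep)$. For $b\sim a$ the operators $P_{\le b}$ have bounded total variation on $I$, so they are bounded on $\cV(I)$. Let $\xi_I$ be the value of $\xi$ at the left endpoint of $I$, and let $\Pi$ be the sharp projection onto $|\xi-\xi_I|\ge a/16$.

We call $I$ \emph{short} if $\inf_IN\ge\sqrt\ep\,a$. In that case $\int_IN^2\,dt\le\sqrt\ep$. If $I$ is not short, then $\sup_IN\le2\sqrt\ep\,a$.

The following statement contains Theorem \ref{LTS}.

\begin{theorem}\label{AB}
There is $C_0$ such that, if $\ep$ is small enough, then for every $a>0$, every $a$-interval $I$ and every wave $z$,
\begin{gather}
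\|P_{>a}z\|_{\cV(I)}\le C_0\|z\|_2,\tag{A}\\
\int_I\int(\psi_b*|P_{\le a}z|^2)\,|e^{it\Delta}g|^2\le C_0\frac ba\|z\|_2^2\|g\|_2^2.\tag{B}
\end{gather}
In \textup{(B)}, $0<b\le a$ and $\hat g$ is supported in $|\xi-\xi_I|\ge16a$.
\end{theorem}

The proof is by induction on the level $a$. We use the quantities
\begin{gather*}
E_a=V-|P_{\le a}u|^2,\qquad R_a(z)=|P_{\le a}z|^2-|P_{\le a/2}z|^2,\\
\cO_a(I)=\|\min(1,|D|/a)V\|_{L^2(I\times\R^2)},\qquad H_a(I)=\sup_{\|c\|_2\le1}\|P_{>a}fc\|_{\cV(I)}.
\end{gather*}
We also write the equation for $w=P_{\le a}z$ as
\begin{equation}\label{weq}
iw_t+\Delta w=(S_{\le a}V)w+\cN,\qquad\cN=P_{\le a}(Vz)-(S_{\le a}V)P_{\le a}z+i(\partial_tP_{\le a})z .
\end{equation}
The estimates needed for the inductive step are collected in the next proposition, which is proved in Section 6. In it, implicit constants depend on $C_0$ but not on $\ep$. The letter $\eta$ denotes quantities that tend to $0$ with $\ep$ when $C_0$ is fixed. The function $\delta_*$ is bounded, nondecreasing and independent of $\ep$, and $\delta_*(0+)=0$.

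\begin{proposition}\label{est}
Assume \textup{(A)} and \textup{(B)} for all levels at most $a/2$ and all intervals in $[0,T]$. Let $I\subset[0,T]$ be an $a$-interval, $z$ a wave, $\zeta=\Pi\zeta\in\cV(I)$, and $\mu=\sup_IN/a$. Then the following hold on $I$.
\begin{enumerate}
\item[(i)] $\||\zeta||z|\|_{L^2}\lesssim\|\zeta\|_\cV\|z\|_2$.
\item[(ii)] $\|R_a(z)\|_{L^2}\lesssim\|z\|_2\|P_az\|_\cV$. If $z$ has rank at most $m$, then
\[
\|R_a(z)\|_{L^2_t\dot H^{1/2}}\lesssim a^{1/2}\log(2m)\|z\|_\infty\|P_az\|_\cV .
\]
\item[(iii)] $\|E_a\|_{L^2}\le\delta_*(\mu)H_a(I)$, and $\|E_a\|_{L^2}+\cO_a(I)\le\min(\eta,\delta_*(\mu))$.
\item[(iv)] $\|\Pi\cD(Gz)\|_\cV\lesssim\|G\|_{L^2}\|z\|_2$ for scalar $G$, and $\|\Pi\cD(V\zeta)\|_\cV\le\eta\|\zeta\|_\cV$.
\item[(v)] In \eqref{weq}, $\sup_y\||w(\cdot-y)||\cN|\|_{L^1}\lesssim\cO_a(I)\|z\|_2^2+\ep\|z\|_2\sup_t\|P_{>a/2}z\|_2$.
\end{enumerate}
\end{proposition}

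Translating $\zeta$ or $G$, we may replace $z$ in (i) and (iv) by a translate. We may therefore replace it by its convolution with a kernel $k(t,y)$, at the cost of the factor $\int\sup_t|k|\,dy$. This will be used without comment.

\begin{proof}[Proof of Theorem \ref{AB}]
On a short interval, $\|u\|_X+\|V\|_{L^2}\lesssim1$. Theorem \ref{local}(3) and \eqref{control} then give $\|z\|_{L^4}+\|z\|_\cV\lesssim\|z\|_2$. H\"older's inequality gives $\||w||\cN|\|_{L^1}\lesssim\|z\|_2^2$. With Lemma \ref{virial}, this proves (A) and (B) on short intervals, with a constant depending only on $u$. For fixed $T$ and small $a$, all $a$-intervals in $[0,T]$ are short. This starts the induction.

Assume (A) and (B) at levels at most $a/2$, and let $I$ be an $a$-interval. By Lemma \ref{virial}, (iii) and (v), estimate (B) holds at level $a$ with constant $C_1(1+\eta)$, where $C_1$ is absolute.

Let $\Pi'$ be the projection onto $|\xi-\xi_I|\ge7a/8$. Then $P_{>a}=P_{>a}\Pi'$, and $\Pi'$ annihilates $|P_{\le a/16}u|^2P_{\le a/4}z$. Hence
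\[
(i\partial_t+\Delta)\Pi'z=\Pi'(VP_{>a/4}z)+\Pi'(E_{a/16}P_{\le a/4}z).
\]
By (iv), with $C_1$ again absolute,
\begin{equation}\label{rec}
\|P_{>a}z\|_{\cV(I)}\le C_1\inf_{t\in I}\|P_{>a/4}z(t)\|_2+\eta\|P_{>a/4}z\|_{\cV(I)}+C\|E_{a/16}\|_{L^2(I\times\R^2)}\|z\|_2 .
\end{equation}
Split $I$ into $16$ intervals of level $a/16$, or into $4$ of level $a/4$. By (iii) and the induction hypothesis, the right side is at most $(C_1+\eta)\|z\|_2$. Choose $C_0$ larger than $2C_1$ and than the constant for short intervals, and then choose $\ep$ small. Neither choice depends on $T$.
\end{proof}

\section{Proof of the bilinear estimates}
We prove Proposition \ref{est}. Its hypothesis at level $a$ implies its hypothesis at every lower level. So each part, once proved, may be used at all levels $b\le a$. By (A), subdivision and the identities $P_{>b}=P_{>b}P_{>b/4}$, $P_b=P_bP_{>b/4}$,
\begin{equation}\label{crude}
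\|P_{>b}z\|_{\cV(I)}\lesssim\frac ab\|z\|_2,\qquad\|P_bz\|_{\cV(I')}\lesssim\|z\|_2\ \text{ on $b$-intervals }I'\qquad(b\le a).
\end{equation}
Put $a'=2^{-10}a$. On each of the $2^{10}$ $a'$-intervals making up $I$, estimate (B) at level $a'$ applies to every $g=\Pi g$.

\begin{proof}[Proof of \textup{(i)}]
For $b\le a'/2$ we have $|P_{\le b}z|^2\lesssim\psi_b*|P_{\le a'}z|^2$. So (B) and Lemma \ref{transfer} give
\begin{equation}\label{gain}
\big\||\zeta||P_{\le b}z|\big\|_{L^2}\lesssim(b/a)^{1/2}\|\zeta\|_\cV\|z\|_2 .
\end{equation}
Since $\zeta$ and $P_{>a'/2}z$ are controlled in $L^4$ by \eqref{crude}, (i) follows. It shows in turn that \eqref{gain} holds for all $b\le a$. Using (i) on $b$-intervals, we also get
\begin{equation}\label{band}
\sup_y\big\||P_bz||z(\cdot-y)|\big\|_{L^2(I\times\R^2)}\lesssim(a/b)^{1/2}\|z\|_2^2\qquad(b\le a).
\end{equation}
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
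Let $z$ have rank at most $m$. We first show that for $b\le a$,
\begin{equation}\label{coh}
\|\langle\zeta,P_bz\rangle\|_{L^2_t\dot H^{1/2}}\lesssim a^{1/2}\|z\|_\infty\|\zeta\|_\cV .
\end{equation}
By Lemma \ref{transfer} we may take $\zeta=e^{it\Delta}g$. Then $\langle P_bz,\zeta\rangle$ is the density of the operator $P_b(zg^*)e^{-it\Delta}$. Here $zg^*$ is a wave indexed by $L^2(\R^2)$, and $\|zg^*\|_2\le\|z\|_\infty\|g\|_2$. On a $b$-interval, $P_b(zg^*)$ has Fourier support in a fixed ball of radius $3b$. Lemmas \ref{HS} and \ref{transfer} and \eqref{crude} give the bound $b^{1/2}\|z\|_\infty\|g\|_2$ there. Summing squares over $a/b$ intervals proves \eqref{coh}.

Next split $P_{\le b}z$ into $O(\log2m)$ dyadic pieces and a remainder $P_{\le b'}z$ with $b'\le b/m$. For the remainder, \eqref{gain} and $\|z\|_2\le m^{1/2}\|z\|_\infty$ give
\[
\|\langle\zeta,P_{\le b'}z\rangle\|_{L^2}\lesssim\|z\|_\infty\|\zeta\|_\cV .
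\]
We have $R_a(z)=\re\langle P_az,P_{\le a}z+P_{\le a/2}z\rangle$. With $\zeta=P_az$ all products have frequency $O(a)$, so the second estimate in (ii) follows. The first follows from (i).

If instead $b\le a'$, all products have frequency at least $a/32$. The same splitting then gives
\begin{equation}\label{coh2}
\|\langle\zeta,P_{\le b}z\rangle\|_{L^2}\lesssim\log(2m)\|z\|_\infty\|\zeta\|_\cV\qquad(b\le a').
\end{equation}
\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
For $K\ge2^{10}$ write
\[
E_a=\re\big\langle P_{>a}u,(1+P_{\le a})P_{>a/K}u\big\rangle+2\re\sum_m\langle P_{>a}u^m,P_{\le a/K}u^m\rangle .
\]
Lemma \ref{upgrade}, \eqref{crude} and Theorem \ref{crit}(b) give
\[
\|P_{>a}u\|_{L^4}\lesssim H_a(I),\qquad\|P_{>a/K}u\|_{L^4}\lesssim K^{2/3}\varpi\big(1/(K\mu)\big)^{1/3}.
\]
By \eqref{gain} and \eqref{coh2}, the $L^2$ norm of the sum over $m$ is at most a constant times
\[
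H_a(I)\sum_m\lambda_mm^{1/2}\min\big(\log2m,(m/K)^{1/2}\big)\lesssim H_a(I)K^{-1/5}.
\]
Optimizing in $K$ gives $\|E_a\|_{L^2}\le\delta_*(\mu)H_a(I)$. Also $H_a(I)\lesssim1$ by \eqref{crude}. If $I$ is not short, then $\mu\le2\sqrt\ep$, so $\|E_a\|_{L^2}\le\eta$. If $I$ is short, then $\|E_a\|_{L^2}\lesssim\|V\|_{L^2}\le\eta$ by Theorem \ref{crit}(d).

Finally $S_{>b}V=S_{>b}E_{b/4}$. Subdividing $I$, we get
\[
\cO_a(I)\lesssim\sum_{b\le a}\frac ba\|S_{>b}V\|_{L^2}\lesssim\sum_{b\le a}\Big(\frac ba\Big)^{1/2}\min\big(\eta,\delta_*(4\mu a/b)\big).
\]
This proves (iii), after enlarging $\eta$ and $\delta_*$.
\end{proof}

\begin{proof}[Proof of \textup{(iv)}]
Normalize $\|G\|_{L^2}=\|z\|_2=1$. For $b\le a$, duality, \eqref{gain} and the Strichartz estimate give
\[
\Big\|\Pi\int_s^te^{-i\tau\Delta}GP_bz\,d\tau\Big\|_2\lesssim\|G\|_{L^2(s,t)}\min\big((b/a)^{1/2},\|P_bz\|_{L^4(s,t)}\big).
\]
By \eqref{crude}, $\|P_bz\|_{L^4(I\times\R^2)}\lesssim(a/b)^{1/4}$. Taking the geometric mean bounds the right side by $(b/a)^{1/8}\omega^{5/8}$. The term $GP_{>a}z$ gives $\omega^{3/4}$. The first estimate now follows from \eqref{control} by summing over $b$.

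For the second estimate, it suffices to work on one $a'$-interval. Normalize $\|\zeta\|_\cV=1$. Write $V=E_{a'}+\rho$, where $\rho=\sum_m\rho^m$ and $\rho^m=|P_{\le a'}u^m|^2$. The term $E_{a'}\zeta$ contributes $\eta\,\omega^{3/4}$ by (iii).

We claim that for $\nu\le4a'$ and $v=e^{it\Delta}g$, with $g=\Pi g$ and $\|g\|_2=1$,
\begin{equation}\label{kato}
\iint(\psi_\nu*\rho)|v|^2\lesssim(\nu/a)^{1/6}.
\end{equation}
By (B), the contribution of $\rho^m$ is $O(\lambda_mm\nu/a)$. For a second bound put $\nu'=a'm^{-1/3}$. We have $|S_{\le\nu'}\rho^m|\lesssim\psi_{\nu'}*\rho^m$, and $\psi_\nu*$ is a multiple of an average of translations. So by (B), $S_{\le\nu'}\rho^m$ contributes $O(\lambda_mm^{2/3})$. By (ii) and \eqref{crude}, applied on $b$-intervals,
\[
\|S_{>\nu'}\rho^m\|_{L^2}\lesssim(\nu')^{-1/2}\sum_{\nu'/4\le b\le a'}\|R_b(u^m)\|_{L^2_t\dot H^{1/2}}\lesssim\lambda_mm^{2/3}\log^2(2m).
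\]
We pair this part with $|v|^2\in L^2$. Altogether, the left side of \eqref{kato} is at most a constant times
\[
\sum_mm^{-3/4}\min(m\nu/a,\,m^{7/10})\lesssim(\nu/a)^{1/6}.
\]
This proves \eqref{kato}. By Lemma \ref{transfer}, it also holds with $\zeta$ in place of $v$.

Now $\rho=\sum_{\nu\le4a'}S_\nu\rho$ and $|S_\nu\rho|\lesssim\psi_\nu*\rho$. Also $S_\nu\rho=S_\nu(E_{\nu/8}-E_{a'})$, so $\|S_\nu\rho\|_{L^2}\lesssim\eta(a/\nu)^{1/2}$ by (iii). Duality with \eqref{kato}, and \eqref{duh}, give the two bounds
\[
\Big\|\Pi\int_s^te^{-i\tau\Delta}(S_\nu\rho)\zeta\,d\tau\Big\|_2\lesssim\min\big((\nu/a)^{1/6}\omega^{1/2},\ \eta(a/\nu)^{1/2}\omega^{3/4}\big).
\]
Their geometric mean with weights $4/5$ and $1/5$ is $\eta^{1/5}(\nu/a)^{1/30}\omega^{11/20}$. Apply \eqref{control} and sum over $\nu$.
\end{proof}

\begin{proof}[Proof of \textup{(v)}]
We have $\|(\partial_tP_{\le a})z\|_2\lesssim a^{-1}N^3\|P_{>a/2}z\|_2$, which accounts for the last term in (v). Since $\int k_a=1$, the rest of $\cN$ equals (compare \cite{CET})
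\[
\iint k_a(y)k_a(y')\big(V(\cdot-y)-V(\cdot-y')\big)(\tau_yz-z)\,dy\,dy'.
\]
By Plancherel's theorem, the difference of potentials has $L^2$ norm $O((1+a|y|+a|y'|)\cO_a(I))$. On the range of $P_b$, the operator $\tau_y-1$ is a convolution with $\int\sup_t|k|\lesssim b|y|$. By \eqref{band}, and (i) for $P_{>a}z$,
\[
\sup_{y_0}\big\||w(\cdot-y_0)||\tau_yz-z|\big\|_{L^2}\lesssim\Big(1+\sum_{b\le a}b|y|(a/b)^{1/2}\Big)\|z\|_2^2\lesssim(1+a|y|)\|z\|_2^2 .
\]
Cauchy--Schwarz and the rapid decay of $k_a$ complete the proof.
\end{proof}

\section{Frequency localized interaction Morawetz estimate and the proof of Theorem \ref{main}}
Proposition \ref{est} and \eqref{rec} now hold at all levels. If $I$ is an $a/16$-interval with $\sup_IN\le C\ep a$, then (iii) bounds the last term of \eqref{rec} by $\eta H_{a/16}(I)\|z\|_2$. We fix $\ep$ so small that this $\eta$, and those in \eqref{rec} and (iv), are at most $2^{-14}$. From now on constants may depend on $\ep$.

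For dyadic $n\ge2$ put
\[
M_n=\sum_{j<n}\lambda_j,\qquad\theta_n=\sum_{m\ge n\text{ dyadic}}\lambda_mm^{1/2}\log^{3/2}(2m).
\]

\begin{lemma}\label{seq}
$\liminf_{n\to\infty}M_n\theta_n=0$.
\end{lemma}
\begin{proof}
The sequence $c_k=2^{3k/4}\lambda_{2^k}$ belongs to $l^{4/3}$, and so does $d_k=\sum_l2^{-|k-l|/8}c_l$. For $n=2^k$ we have $M_n\lesssim2^{k/4}d_k$ and $\theta_n\lesssim2^{-k/4}k^{3/2}d_k$. Hence $M_n\theta_n\lesssim(kd_k^{4/3})^{3/2}$. Since $\sum_kd_k^{4/3}<\infty$, we have $\liminf kd_k^{4/3}=0$.
\end{proof}

The next estimate controls the density of a spectral block without any loss in $L$.

\begin{lemma}\label{block}
If $\sigma(I)=\ep L$ and $z$ is a wave of rank at most $m$, then
\[
\big\||P_{\le L}z|^2\big\|_{L^2_t\dot H^{1/2}(I)}\lesssim m^{1/2}\log^{3/2}(2m)\,\|z\|_\infty^2\,\big(L^{1/2}+\|V\|_Z\big).
\]
\end{lemma}
\begin{proof}
For $b\le L$, divide $I$ into $L/b$ intervals $I'$ with $\sigma(I')=\ep b$. We have
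\[
(i\partial_t+\Delta)P_bz=VP_bz+\int(k_b-k_{b/2})(y)\big(V(\cdot-y)-V\big)\tau_yz\,dy+i(\partial_tP_b)z .
\]
On $I'$, apply the projection $\Pi$ of level $b$, which fixes $P_bz$, and use (iv). The first term on the right is absorbed. Let $Q_b$ be the projection onto $b/2\le|\xi-\xi(t)|\le2b$. Averaging over the initial time in Duhamel's formula, we obtain
\[
\|P_bz\|_{\cV(I')}^2\lesssim\frac1{\sigma(I')}\int_{I'}\|Q_bz\|_2^2N^3\,dt+\cO_b(I')^2\|z\|_2^2 .
\]
Now $\sum_b\|Q_bz\|_2^2\lesssim\|z\|_2^2$ and $\sum_{b\le L}b\min(1,|\xi|/b)^2\lesssim\min(|\xi|,L)$. Therefore
\[
\Sigma:=\sum_{b\le L}b\sum_{I'}\|P_bz\|_{\cV(I')}^2\lesssim m\|z\|_\infty^2\big(L+\|V\|_Z^2\big).
\]

Write $|P_{\le L}z|^2=\sum_{b\le L}R_b(z)$. At frequency $\xi$ only $b\ge|\xi|/4$ contribute. There are $O(\log2m)$ such values with $b\le m|\xi|$, and $\sum_{b>m|\xi|}|\xi|/b\lesssim1/m$. By Cauchy--Schwarz and (ii),
\[
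\big\||P_{\le L}z|^2\big\|_{L^2_t\dot H^{1/2}}^2\lesssim\log(2m)\sum_b\|R_b\|_{L^2_t\dot H^{1/2}}^2+\frac1m\sum_bb\|R_b\|_{L^2}^2\lesssim\log^3(2m)\|z\|_\infty^2\,\Sigma .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{FLM}]
Fix $n$. Below, $o(1)$ denotes a bounded function of $L$ which tends to $0$ as $L\to\infty$. It may depend on $n$, but not on $I$. Implicit constants do not depend on $n$.

Let $z=(u_j)_{j<n}$, $w=P_{\le L}z$ and $\rho=|w|^2$. By \eqref{weq},
\[
iw_t+\Delta w=(\rho+W)w+\cN,\qquad W=S_{\le L}V-\rho=\sum_{m\ge n}|P_{\le L}u^m|^2+r,
\]
where $r=S_{\le L}E_L-S_{>L}(E_{L/4}-E_L)$ has frequency at most $4L$. Since $N\le1$, (iii) shows that $r$ and $S_{>L}V$ are $o(1)$ in $L^2$. By Lemma \ref{block},
\begin{equation}\label{Wbound}
\|W\|_{L^2_t\dot H^{1/2}}\lesssim\theta_n\big(L^{1/2}+\|V\|_Z\big)+o(1)L^{1/2}.
\end{equation}
Put $\tilde\nabla=\nabla-i\xi(t)$. By (iii), (v) and Theorem \ref{crit}(b),
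\begin{equation}\label{small}
\sup_y\big\||w(\cdot-y)||\cN|\big\|_{L^1}=o(1),\qquad\sup_t\|\tilde\nabla w\|_2=o(1)L .
\end{equation}

We use the interaction Morawetz functional of \cite{CGT,PV}, truncated in frequency as in \cite{CKSTT,D,YZ}. With $p=\im\langle\nabla w,w\rangle$ and $\Omega(x)=x/|x|$, let
\[
\mathcal M(t)=\iint\rho(y)\,\Omega(x-y)\cdot p(x)\,dx\,dy .
\]
The local conservation laws are
\begin{align*}
\partial_t\rho&=-2\nabla\cdot p+2\im\langle\cN,w\rangle,\\
\partial_tp_k&=-2\partial_l\re\langle\partial_kw,\partial_lw\rangle+\tfrac12\partial_k\Delta\rho-\rho\,\partial_k(\rho+W)+\re\big(\langle\cN,\partial_kw\rangle-\langle\partial_k\cN,w\rangle\big).
\end{align*}
Since $w$ has bounded frequency support, we may integrate by parts after regularizing $\Omega$. This gives
\begin{align*}
\mathcal M'={}&2\iint\partial_l\Omega_k(x-y)\big[\rho(y)\re\langle\partial_kw,\partial_lw\rangle(x)-p_k(x)p_l(y)\big]+\frac12\iint\frac{\rho(x)^2\rho(y)}{|x-y|}\\
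&+\frac12\iint\frac{\nabla\rho(x)\cdot\nabla\rho(y)}{|x-y|}-\int\rho\,(\Omega*\rho)\cdot\nabla W+\mathcal R,\\
\mathcal R={}&\iint\Omega(x-y)\cdot\Big[2p(x)\im\langle\cN,w\rangle(y)+\rho(y)\re\big(\langle\cN,\nabla w\rangle-\langle\nabla\cN,w\rangle\big)(x)\Big].
\end{align*}
The first integral in $\mathcal M'$ is nonnegative. To see this, symmetrize in $x$ and $y$, and use $\nabla\Omega\ge0$ together with $|e\cdot p|\le|w||e\cdot\nabla w|$. The second integral is nonnegative, and the third is a positive multiple of $\|\rho\|_{\dot H^{1/2}}^2$.

Since $\Omega$ is odd, $\mathcal M$ and $\mathcal R$ do not change when $\nabla$ is replaced by $\tilde\nabla$, also in $p$. On $w$ and $\cN$, the operator $\tilde\nabla$ acts as a convolution with $\int\sup_t|k|\lesssim L$. So \eqref{small} gives
\[
\sup_I|\mathcal M|+\int_I|\mathcal R|\,dt=o(1)L .
\]

Multiplication by $\Omega$ is bounded on $\dot H^{1/2}(\R^2)$. This follows from the Gagliardo seminorm, the bound $\int|\Omega(x)-\Omega(y)|^2|x-y|^{-3}dx\lesssim|y|^{-1}$, and Hardy's inequality. Since $\int\rho\le M_n$, averaging over translations gives $\|\rho(\Omega*\rho)\|_{\dot H^{1/2}}\lesssim M_n\|\rho\|_{\dot H^{1/2}}$. We conclude that
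\[
\|\rho\|_{L^2_t\dot H^{1/2}}^2\lesssim M_n\|W\|_{L^2_t\dot H^{1/2}}\|\rho\|_{L^2_t\dot H^{1/2}}+o(1)L .
\]
Now use $V=\rho+W+S_{>L}V$, \eqref{Wbound} and $M_n\ge\lambda_1$ to obtain
\[
\|V\|_Z\le CM_n\theta_n\big(L^{1/2}+\|V\|_Z\big)+o(1)L^{1/2}.
\]
The left side is finite because $I$ is compact. By Lemma \ref{seq} we can choose $n$ so that $CM_n\theta_n$ is as small as we like. This proves the theorem.
\end{proof}

The following result shows that $m_0=\infty$, and so completes the proof of Theorem \ref{main}.

\begin{theorem}
The solution described in Theorem \ref{crit} does not exist.
\end{theorem}
\begin{proof}
\textbf{Case 1.} Quasi-soliton: $\int_0^\infty N^3\,dt=\infty$. Let $I=J_0\cup\dots\cup J_k$ and $L=\sigma(I)/\ep$, so that $L\to\infty$ as $k\to\infty$. By Theorem \ref{crit}(a) and (c), for large $k$,
\[
\|V\|_Z^2\gtrsim\sum_{i\le k}N_i\sim\sigma(I)=\ep L .
\]
This contradicts Theorem \ref{FLM}.

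\smallskip
\noindent\textbf{Case 2.} Rapid frequency cascade: $\kappa(t):=\int_t^\infty N^3\,ds<\infty$. By Theorem \ref{crit}(a), $N(t)\to0$ and $\xi(t)$ converges. After a Galilean transformation, $N(t)+|\xi(t)|\lesssim\kappa(t)$.

We first prove additional regularity. Fix $t$, and for $a\ge\kappa(t)/\ep$ let $h(a)=\sup_TH_a([t,T])$. By (A), $h(a)\le C_0$. If $c\in\fS^2$, then $\|P_{>a/4}f(T)c\|_2\to0$ as $T\to\infty$, by Theorem \ref{crit}(b) and density. Apply \eqref{rec} to $z=fc$ on $[t,T]$ and let $T\to\infty$. By our choice of $\ep$,
\[
h(a)\le2^{-14}\big(h(a/4)+h(a/16)\big)\qquad(a\ge16\kappa(t)/\ep).
\]
Since $4^3+16^3<2^{14}$, induction gives
\begin{equation}\label{decay}
h(a)\lesssim(\kappa(t)/a)^3 .
\end{equation}
In particular $\|\nabla^kf(t)\|_\infty\lesssim\kappa(t)^k$ in operator norm, for $k=1,2$. Sobolev embedding then gives $\sum_j|f_j(t,x)|^2\lesssim1$, so $V$ is bounded. Hence $f_j\in L^\infty_tH^2\cap W^{1,\infty}_tL^2$.

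Let $I=[0,T]$ with $T\ge1$, and let $L=\sigma(I)/\ep\sim1$. All bounds below are uniform in $T$. By Theorem \ref{FLM}, $\|V\|_Z\lesssim1$. For a wave $z=fc$ of rank at most $m$, write
\[
|z|^2=|P_{\le L}z|^2+\sum_{b>L}R_b(z).
\]
Use Lemma \ref{block} for the first term, which has frequency $O(1)$. For the others use (ii) and the bound $\|P_bz\|_{\cV(I)}\lesssim b^{-3}\|z\|_2$, which follows from \eqref{decay}. Thus $|z|^2$ has norm $O(m^{1/2}\log^{3/2}(2m)\|z\|_\infty^2)$ in $L^2_t(\dot H^{1/2}\cap\dot H^1)$. With $\rho_{\ge n}=\sum_{j\ge n}|u_j|^2$, we obtain
\begin{equation}\label{c1}
\|\rho_{\ge n}\|_{L^2_t(\dot H^{1/2}\cap\dot H^1)}\lesssim\theta_n,\qquad\sup_j\big\||f_j|^2\big\|_{L^2_t\dot H^{1/2}}\lesssim1 .
\end{equation}
Also, by \eqref{band} for $b\le L$, and by (i) and \eqref{decay} for $b>L$,
\begin{equation}\label{c2}
\|\bar f_j\tilde\nabla f_j\|_{L^2}\lesssim\sum_{b\le L}b(L/b)^{1/2}+\sum_{b>L}b^{-2}\lesssim1 .
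\end{equation}

Let $z=(u_j)_{j<n}$ and $\mathcal E_n=\int|\nabla z|^2+\frac12|z|^4$. The regularity established above justifies the identity
\[
\mathcal E_n'=-2\sum_{j<n}\lambda_j\int\nabla\rho_{\ge n}\cdot\big(\xi(t)|f_j|^2+\im(\bar f_j\tilde\nabla f_j)\big)\,dx .
\]
By \eqref{c1} and \eqref{c2}, $|\mathcal E_n(T)-\mathcal E_n(0)|\lesssim M_n\theta_n$. For fixed $n$ we have $\mathcal E_n(T)\to0$ as $T\to\infty$, by the Gagliardo--Nirenberg inequality and $\|\nabla f_j(T)\|_{L^2}\lesssim\kappa(T)$. Hence
\[
\|\nabla u_1(0)\|_{L^2}^2\le\mathcal E_n(0)\lesssim M_n\theta_n\qquad\text{for every dyadic }n\ge2 .
\]
Lemma \ref{seq} gives $u_1(0)=0$. Since $u$ is ordered, $u=0$, a contradiction.
\end{proof}

\end{document}
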